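\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{n-1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Obstacle problems without Harnack inequalities]
{Obstacle problems for stable operators\\ without Harnack inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Ros-Oton and Weidner on the obstacle problem for stable operators with singular kernels: solutions are $C^{1+s}$, they have a uniform expansion at every free boundary point, and the free boundary is $C^{1,\gamma}$ near regular points. No form of the Harnack inequality is used. The argument needs only $C^{1,1}$ obstacles. With a smaller exponent in the expansion, it applies to every nondegenerate symmetric stable operator.
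\end{abstract}

\maketitle

\section{Introduction}

This paper is about the regularity of solutions and free boundaries in the obstacle problem
\begin{equation}\label{eq:OP}
\min\{Lu,\,u-\phi\}=0\quad\text{in }\R^n,
\end{equation}
for a symmetric stable operator of order $2s\in(0,2)$,
\begin{equation}\label{eq:L}
Lu(x)=\mathrm{p.v.}\int_{\R^n}\big(u(x)-u(x+y)\big)K(\dd y),\qquad
K(\dd y)=\frac{\dd r}{r^{1+2s}}\,\mu(\dd\theta),\quad y=r\theta .
\end{equation}
Here $\mu$ is an even, nonnegative measure on $\Sp$, and ellipticity means that
\begin{equation}\label{eq:G}\tag{$\mathcal G$}
\inf_{e\in\Sp}\int_{\Sp}|e\cdot\theta|^2\,\dd\mu\ge\lambda>0,\qquad \mu(\Sp)\le\Lambda .
\end{equation}

\subsection{Background}
For $L=(-\Delta)^s$, the optimal $C^{1+s}$ regularity of $u$ and the $C^{1,\gamma}$ regularity of the free boundary near regular points come from the works \cite{Sil07,ACS08,CSS08}. Caffarelli, Ros-Oton and Serra \cite{CRS17} found a method, based on convex blow-ups and a boundary Harnack principle, which works when $\mu$ has a density between two positive constants. Figalli, Ros-Oton and Serra \cite{FRS23} made it quantitative and obtained the uniform $C^{1+s}$ estimate. See \cite[Chapter 4]{FR24} for an exposition, and \cite{RW24} for nonhomogeneous kernels comparable to $|y|^{-n-2s}$.

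Under \eqref{eq:G} alone the Harnack inequality can fail. There is a linear theory that does without it \cite{RS16,GR26}. For the obstacle problem, Ros-Oton and Weidner \cite{RW23} proved a substitute for the boundary Harnack principle when $\mu$ has a density in $L^p$ with $p>\frac n{2s}$, and deduced the regularity of solutions and free boundaries for these operators. They left the general case open, and identified the classification of blow-ups as the missing step.

\subsection{Main results}
We write $D_hw=w(\cdot+h)-w$. We first classify blow-ups, for all stable operators.

\begin{theorem}[Classification of blow-ups]\label{thm:class}
Let $L$ satisfy \eqref{eq:L} and \eqref{eq:G}, and let $0<\beta<\min\{1,2s\}$. Let $v\ge0$ be convex in $\R^n$, with $v(0)=0$ and $|\nabla v|\le N(1+|x|)^\beta$ for some $N$. Assume that
\[
L(D_hv)\ge0\quad\text{in }\{v>0\},\qquad\text{for all }h\in\R^n .
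\]
Then $v=\kappa(x\cdot e-t)_+^{1+s}$ for some $\kappa,t\ge0$ and $e\in\Sp$.
\end{theorem}

Our main purpose is to give a simple proof of the following result.

\begin{theorem}\label{thm:main}
Let $L$ satisfy \eqref{eq:L} and \eqref{eq:G}. Assume that either
\begin{itemize}
\item[(a)] $\mu$ has a density with $L^p(\Sp)$ norm at most $\Lambda$ for some $p>\frac n{2s}$, and $0<\alpha<\min\{s,1-s\}$; or
\item[(b)] $\mu$ is arbitrary, and $0<\alpha<s\min\{s,1-s\}$.
\end{itemize}
Let $\phi\in C^{1,1}_c(\R^n)$, set $C_0=\|\phi\|_{C^{1,1}(\R^n)}$, and let $u$ be a weak solution of \eqref{eq:OP}. Then:
\begin{itemize}
\item[(i)] $\|u\|_{C^{1+s}(\R^n)}\le CC_0$, with $C=C(n,s,\lambda,\Lambda)$.
\item[(ii)] For every $x_0\in\partial\{u>\phi\}$ there are $c_{x_0}\ge0$ and $e\in\Sp$ such that
\[
\Big|u(x)-\phi(x)-c_{x_0}\big((x-x_0)\cdot e\big)_+^{1+s}\Big|\le CC_0|x-x_0|^{1+s+\alpha}\quad\text{in }B_1(x_0),
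\]
with $C=C(n,s,\lambda,\Lambda,\alpha)$.
\item[(iii)] If $c_{x_0}>0$, then $\partial\{u>\phi\}$ is a $C^{1,\gamma}$ graph near $x_0$, with $\gamma=\gamma(s,\alpha)>\alpha$.
\end{itemize}
\end{theorem}

Case (a) contains the main theorem of Ros-Oton and Weidner \cite[Theorem 1.3]{RW23}, which is stated for $C^{2,\eps}$ obstacles. (The upper bound in \eqref{eq:G} follows from the $L^p$ bound, up to a dimensional factor.) Case (b) comes with the same proof. Together with Theorem \ref{thm:class}, it answers the question left open in \cite{RW23}; we know of no earlier answer.

\subsection{Difficulties and strategy of proof}
In \cite{RW23}, blow-ups are classified by means of an a priori $C^{1,\tau}$ estimate, a sharp weak Harnack inequality (Moser iteration), a local boundedness estimate (De Giorgi iteration), an $L^q$ growth bound, and a boundary Harnack principle outside convex cones. The free boundary is then treated with barriers in cones, an adaptation of \cite[Proposition 5.4]{RS17}, the linear theory in $C^{1,\gamma}$ domains, and an iteration from \cite{FRS23}. We use none of these results. The only facts about $L$ that we import are the interior estimate and the two Liouville theorems of \cite{RS16}, on which \cite{RW23} also relies.

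\subsubsection*{Classification}
Let $\Sigma$ be the largest cone in the contact set of a convex solution. The solution is monotone in each direction of $\Sigma$. By the maximum principle, this monotonicity survives a small change of direction, unless the blow-down is invariant in that direction. So $\partial\Sigma$ lies in a hyperplane, and $\Sigma$ is either a half-space or a removable set.

\subsubsection*{From blow-ups to regularity}
We use one observation twice. Let $b>s$, and blow up a function $w$ at the radius that maximizes $R^{-b}\|w\|_{L^\infty(B_R)}$ over $R\ge r$. If the limit is $s$-homogeneous, then that radius must be essentially $r$. For $w=\nabla(u-\phi)$, this gives flatness of the free boundary at all scales below a nondegenerate one (Lemma \ref{lem:flat}). For linear equations in flat domains, it gives a single inequality (Proposition \ref{prop:linear}) which yields both (ii) and (iii).

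\subsubsection*{Sources of the ideas}
Semiconvexity is proved as in \cite{Sil07}. Convex blow-ups, their blow-downs, and the dichotomy at free boundary points are taken from \cite{CRS17,FRS23}. Lemma \ref{lem:mono} is a finite difference version of the classical ``almost positivity'' lemma; see \cite{ACS08,CSS08,CRS17} and, for singular kernels, \cite[Lemma 5.2]{RW23}. Those works apply it once blow-ups are classified, whereas we use it to classify them. Enlarging a cone of monotonicity is an idea of Caffarelli \cite{Caf87}. Proposition \ref{prop:linear} is a variant of the blow-up estimates in \cite{RS16,RS17}, in the spirit of Simon's three-annulus lemma \cite{Sim83}. The remaining borrowings are indicated where they occur.

\subsection{Outline}
Section \ref{sec:prelim} collects the linear tools, and Section \ref{sec:basic} the first properties of weak solutions. In Section \ref{sec:class} we prove Theorem \ref{thm:class} and deduce flatness. Theorem \ref{thm:main} is proved in Section \ref{sec:reg}.

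\section{Preliminaries}\label{sec:prelim}

This section contains what we need to know about $L$. All operators satisfy \eqref{eq:L} and \eqref{eq:G}. Unless we say otherwise, the constants in a statement depend only on $n,s,\lambda,\Lambda$ and the exponents that appear in it.

\subsection{Properties of kernels}
Part (i) below is the observation in \cite[Lemma 2.3]{RW23}. Part (ii) is our only use of the $L^p$ assumption.

\begin{lemma}\label{lem:kernel}
{\rm(i)} Let $\delta_0=\sqrt{\lambda/(2\Lambda)}$. Then $\mu(\{\theta\cdot e\ge\delta_0\})\ge\lambda/4$ for all $e\in\Sp$. In particular, $\supp\mu$ spans $\R^n$, and $K(H\setminus B_1)>0$ for every half-space $H$.

{\rm(ii)} In each case of Theorem \ref{thm:main} there is $\sigma=\sigma(s,\alpha)\in[0,1-s)$ such that
\begin{equation}\label{eq:sigma}
\gamma:=\frac{\alpha}{s+\sigma}\in\big(\alpha,\min\{s,1-s\}\big),\qquad
\sup_{e\in\Sp}\int_{\Sp}|e\cdot\theta|^{-\sigma}\dd\mu\le C .
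\end{equation}
\end{lemma}

\begin{proof}
Since $\mu$ is even, $\lambda\le\delta_0^2\Lambda+2\mu(\{\theta\cdot e\ge\delta_0\})$, which is (i). For (ii), take $\sigma=0$ in case (b), and $\sigma$ close to $1-s$ in case (a). In the latter case the bound is trivial if $n=1$. If $n\ge2$, then $p>1/s$, so the density has $L^{1/s}$ norm at most $C$. As $|e\cdot\theta|^{-\sigma}\in L^{1/(1-s)}(\Sp)$, H\"older's inequality applies.
\end{proof}

\subsection{Solution concepts}
We say that $w$ has \emph{growth} $b$ if $|w|\le N(1+|x|)^b$ in $\R^n$ for some $N$. For $b<2s$, the formula $\langle Lw,\zeta\rangle=\int wL\zeta$ defines a distribution. Equations and inequalities in open sets are understood in this sense.

We write $L_k\to L$ if $\mu_k\to\mu$ weakly; every sequence of operators has a convergent subsequence. We will often use the following \emph{stability} property: if $L_k\to L$, and $w_k\to w$ in $L^1_{\rm loc}$ with uniform growth $b<2s$, then $L_kw_k\to Lw$ as distributions. Indeed, $\langle L_kw_k,\zeta\rangle=L_kf_k(0)$, where the functions $f_k=\int w_k(\cdot+z)\zeta(z)\,\dd z$ converge in $C^2_{\rm loc}$ with uniform growth $b$. So the integral over $\Sp$ converges for each $r$, and dominated convergence applies in $r$.

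In particular, if $\nabla v$ has growth $b<2s$ and $L(D_hv)\ge0$ in an open set for all $h$, then $L(\nabla v)=0$ there: divide by $|h|$ and let $h\to0$ in opposite directions.

Distributional inequalities can be evaluated at touching points, by a standard argument.

\begin{lemma}\label{lem:touch}
Let $w\in C(\R^n)$ have growth $b<2s$, and let $Lw\ge f$ near $x$, with $f$ continuous. If $w-\varphi$ has a local minimum at $x$ for some $\varphi$ that is $C^2$ near $x$, then $Lw(x)\ge f(x)$ pointwise.
\end{lemma}

\begin{proof}
We may assume that the minimum is strict. Let $w_j,f_j$ be mollifications of $w,f$. On a fixed small ball around $x$, the function $w_j-\varphi$ attains its minimum at points $x_j\to x$. Hence $2w_j(x_j)-w_j(x_j+y)-w_j(x_j-y)\le C|y|^2$ for small $|y|$, uniformly in $j$. For small $r$ this gives
\[
f_j(x_j)\le Lw_j(x_j)\le Cr^{2-2s}+\int_{|y|>r}\big(w_j(x_j)-w_j(x_j+y)\big)K(\dd y).
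\]
Let $j\to\infty$, and then $r\to0$. The principal value exists because $w$ satisfies the same one-sided bound on second differences at $x$.
\end{proof}

\subsection{Interior estimate and Liouville theorems}
These are the results that we quote.

\begin{theorem}[{\cite[Theorems 1.1, 2.1 and 4.1]{RS16}; see also \cite[Chapter 2]{FR24}}]\label{thm:RS}
Let $b\in(0,2s)$ and $|w|\le N(1+|x|)^b$ in $\R^n$.
\begin{itemize}
\item[(i)] If $|Lw|\le N$ in $B_1$, then $\|w\|_{C^s(B_{1/2})}\le CN$.
\item[(ii)] If $Lw=0$ in $\R^n$ and $b<1$, then $w$ is constant.
\item[(iii)] If $w$ is continuous, $Lw=0$ in $\{x\cdot e>0\}$ and $w=0$ in $\{x\cdot e\le0\}$, then $w$ is a multiple of $(x\cdot e)_+^s$. Conversely, $L(x\cdot e)_+^s=0$ in $\{x\cdot e>0\}$.
\end{itemize}
\end{theorem}

In \cite{RS16}, (i) is stated for bounded $w$. The form above follows because the part of $w$ outside $B_2$ contributes at most $CN$ to $Lw$ in $B_1$.

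\section{Basic properties of solutions}\label{sec:basic}

Here we extract from the weak formulation the few properties used later. Let
\[
\cE(w,\zeta)=\frac12\iint D_yw(x)\,D_y\zeta(x)\,\dd x\,K(\dd y).
\]
If $\zeta\in C_c^\infty$, then $\cE(w,\zeta)=\int wL\zeta$ for locally Lipschitz $w$ of growth $b<2s$. The symbol of $L$ is $c_s\int|\xi\cdot\theta|^{2s}\dd\mu\asymp|\xi|^{2s}$, so $\cE(w,w)\asymp[w]_{H^s}^2$. As in \cite{RW23}, a \emph{weak solution} of \eqref{eq:OP} is a function $u\in H^s(\R^n)$ such that $u\ge\phi$, and $\cE(u,w-u)\ge0$ for all $w\in H^s(\R^n)$ with $w\ge\phi$.

We call $u$ \emph{normalized} if $|\phi|,|\nabla\phi|,|D^2\phi|\le\frac12$. It suffices to prove Theorem \ref{thm:main} for such solutions, with $C$ in place of $CC_0$. We set
\[
v=u-\phi,\qquad\Omega=\{v>0\}.
\]

\begin{lemma}\label{lem:basic}
Let $u$ be a normalized solution and $s<\beta<\min\{1,2s\}$. Then $0\le v\le1$, $|\nabla v|\le1$ and $D^2v\ge-\mathrm{Id}$ in $\R^n$. Moreover, for all $h\in\R^n$,
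\[
L(\nabla u)=0\quad\text{and}\quad L(D_hv)\ge-C|h|^{1+\beta-2s}\qquad\text{in }\Omega .
\]
\end{lemma}

\begin{proof}
We have $\cE(u,\zeta)\ge0$ for $0\le\zeta\in H^s$. The same is true with $u$ replaced by any of the functions
\[
\bar u=\tfrac12,\qquad \bar u=u(\cdot+h)+\tfrac12|h|,\qquad
\bar u=\tfrac12\big(u(\cdot+h)+u(\cdot-h)\big)+\tfrac14|h|^2,
\]
all of which lie above $\phi$. Take $\zeta=(u-\bar u)_+\in H^s$. Since $u-\zeta\ge\phi$, we have $\cE(u,\zeta)\le0$, and so $\cE(\zeta,\zeta)\le\cE(u-\bar u,\zeta)\le0$. Thus $u\le\bar u$, which gives the three bounds on $v$.

In particular $\Omega$ is open, $Lu=0$ in $\Omega$, and $Lu\ge0$ in $\R^n$. Hence $L(D_hu)\ge0$ and $L(\nabla u)=0$ in $\Omega$. Finally, $[\nabla\phi]_{C^\beta}\le1$, so the second differences of $D_h\phi$ with step $y$ are bounded by $C|y|^\beta\min\{|y|,|h|\}$. Integration gives $|L(D_h\phi)|\le C|h|^{1+\beta-2s}$.
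\end{proof}

\section{Classification of blow-ups}\label{sec:class}

In this section we prove Theorem \ref{thm:class} and deduce that the free boundary is flat at nondegenerate scales.

\subsection{Stability of monotonicity}
Both results rest on the next lemma.

\begin{lemma}\label{lem:mono}
Let $L_k\to L$ and $\eps_k\to0$. Let $v_k\ge0$ be locally Lipschitz functions, whose gradients have uniform growth $\beta<2s$, such that
\[
L_k(D_hv_k)\ge-\eps_k(1+|h|)\quad\text{in }\{v_k>0\},\qquad\text{for all }h\in\R^n.
\]
Assume that $v_k\to v_\infty$ locally uniformly, with $v_\infty$ convex. Let $Q$ be a compact set such that $D_hv_\infty\ge0$ and $D_hv_\infty\not\equiv0$ for all $h\in Q$. Then, for each $R>0$, there are $k_0$ and a neighborhood $Q'$ of $Q$ such that
\[
D_hv_k\ge0\quad\text{in }B_R,\qquad\text{for all }h\in Q',\ k\ge k_0 .
\]
\end{lemma}

\begin{proof}
If not, along a subsequence there are $h_k\to h\in Q$ such that $w_k=D_{h_k}v_k$ is negative somewhere in $B_R$. Note that $w_k\to w:=D_hv_\infty\ge0$ locally uniformly, with uniform growth $\beta$.

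\textbf{Step 1:} \emph{$w$ is positive in a half-space.}
The closed convex set $\{v_\infty=0\}$ is not $\R^n$, so $v_\infty>0$ in some half-space $H=\{x\cdot e>t\}$. By stability, $Lw\ge0$ in $H$. If $w(x)=0$ at a point $x\in H$, then Lemma \ref{lem:touch} gives $\int w(x+y)K(\dd y)\le0$. So $w$ vanishes on all the lines $x+\R\theta$ with $\theta\in\supp\mu$.

Since $\supp\mu$ spans $\R^n$, any point of $H$ can be reached from $x$ by $n$ steps in such directions. The path stays in $H$ if we first take the steps that increase $x\cdot e$. Hence $w=0$ in $H$, and one more step gives $w\equiv0$ in $\R^n$, which is excluded. Thus $w>0$ in $H$.

\textbf{Step 2:} \emph{Touching.}
Let $t_k=-\min_{\overline B_{R+2}}w_k$, so that $0<t_k\to0$. Fix $\chi\in C_c^\infty(B_{R+1})$ with $0\le\chi\le1$ and $\chi=1$ in $B_R$. The minimum of $w_k-t_k\chi$ over $\overline B_{R+2}$ is less than $-t_k$. It is therefore attained at a point $x_k\in B_{R+1}$ with $w_k(x_k)<0$. In particular, $v_k(x_k)>v_k(x_k+h_k)\ge0$. We apply Lemma \ref{lem:touch} at $x_k$, using minimality for $|y|\le1$ and $w_k(x_k)<0$ for $|y|>1$:
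\[
-\eps_k(1+|h_k|)\le L_kw_k(x_k)\le Ct_k-\int_{|y|>1}w_k(x_k+y)K_k(\dd y).
\]
Along a subsequence $x_k\to\bar x$, and we obtain $\int_{|y|>1}w(\bar x+y)K(\dd y)\le0$. This contradicts Step 1 and Lemma \ref{lem:kernel}(i).
\end{proof}

\subsection{Proof of Theorem \ref{thm:class}}

\begin{proof}
Assume $v\not\equiv0$. After increasing $\beta$ slightly, $R^{-1-\beta}\sup_{B_R}v\to0$ as $R\to\infty$. Let $R_k$ maximize this quantity over $R\ge k$, and set
\[
v_k(x)=\frac{v(R_kx)}{\sup_{B_{R_k}}v}.
\]
Then $\sup_{B_1}v_k=1$ and $\sup_{B_R}v_k\le R^{1+\beta}$ for $R\ge1$. By convexity, the gradients $\nabla v_k$ have uniform growth $\beta$. Along a subsequence, $R_k$ increases and $v_k$ converges locally uniformly to a convex function $v_\infty\ge0$, with $v_\infty(0)=0$ and $v_\infty\not\equiv0$. The closed sets $\{v_k=0\}=R_k^{-1}\{v=0\}$ decrease to the cone
\[
\Sigma=\{z: v(tz)=0\text{ for all }t\ge0\}.
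\]
By convexity,
\begin{equation}\label{eq:rec}
v(x+z)=\lim_{t\to\infty}v\big((1-\tfrac1t)x+\tfrac1t\,tz\big)\le v(x)\qquad\text{for }x\in\R^n,\ z\in\Sigma .
\end{equation}

\textbf{Step 1:} \emph{$\partial\Sigma$ lies in a hyperplane.}
The set $V=\{h:D_hv_\infty\equiv0\}$ is a linear subspace, because a periodic convex function on a line is constant. It is not $\R^n$, so it lies in a hyperplane $P=\{x\cdot e=0\}$, with $e\in\Sp$.

Let $z\in\Sigma\setminus V$. By \eqref{eq:rec}, Lemma \ref{lem:mono} applies with $Q=\{-z\}$ and $R=|z|+1$. For all $\bar z$ in a fixed neighborhood of $z$ and all large $k$, it gives
\[
0\le D_{-\bar z}v_k(\bar z)=-v_k(\bar z).
\]
Hence $\bar z\in\Sigma$, and $z$ is an interior point of $\Sigma$. This shows that $\partial\Sigma\subset V\subset P$. Consequently, each of the two open half-spaces bounded by $P$ is either contained in $\Sigma$ or disjoint from it.

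\textbf{Step 2:} \emph{$\Sigma$ is not contained in $P$.}
Suppose it is, and let $w=D_hv_\infty$ with $h\in\R^n$. By stability, $Lw\ge0$ in $\R^n\setminus P$. We claim that $Lw\ge0$ in $\R^n$. Given $0\le\zeta\in C_c^\infty(\R^n)$, let $\zeta_\eps=\zeta\,\chi(x\cdot e/\eps)$, where $\chi\in C_c^\infty(\R)$, $0\le\chi\le1$, and $\chi=1$ near $0$. Then $\cE(w,\zeta-\zeta_\eps)\ge0$. With constants independent of $\eps$, we have $\|\zeta_\eps\|_{L^1}\le C\eps$ and $\|\nabla\zeta_\eps\|_{L^1}\le C$, hence $\|D_y\zeta_\eps\|_{L^1}\le C\min\{|y|,\eps\}$. On the support of $D_y\zeta_\eps$ we have $|D_yw|\le C\min\{|y|,|y|^\beta\}$. By dominated convergence,
\[
|\cE(w,\zeta_\eps)|\le C\int\min\{|y|,|y|^\beta\}\min\{|y|,\eps\}\,K(\dd y)\to0\qquad\text{as }\eps\to0,
\]
and the claim follows.

Since $D_{-h}v_\infty=-w(\cdot-h)$, the claim for $-h$ shows that $Lw=0$ in $\R^n$. By Theorem \ref{thm:RS}(ii), $w$ is constant. Then $v_\infty(h)=w(0)=w(-h)=-v_\infty(-h)\le0$. As $h$ is arbitrary, $v_\infty\equiv0$, a contradiction.

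\textbf{Step 3:} \emph{Conclusion.}
Up to the sign of $e$, we now know that $\Sigma\supset\{x\cdot e\le0\}$. By \eqref{eq:rec}, $v$ is a nondecreasing function of $x\cdot e$, and $\{v>0\}=\{x\cdot e>t\}$ for some $t\ge0$. The function $w=\partial_ev(\cdot+te)$ is a nondecreasing function of $x\cdot e$ that vanishes in $\{x\cdot e<0\}$. In $H=\{x\cdot e>0\}$ it solves $Lw=0$, and so it is continuous there. Let $a\ge0$ be its jump across $\partial H$. Since $w(r\,\cdot)\to a\mathbf 1_H$ as $r\to0$, stability gives $aL\mathbf 1_H=0$ in $H$. But $L\mathbf 1_H>0$ in $H$, so $a=0$. By Theorem \ref{thm:RS}(iii), $w$ is a multiple of $(x\cdot e)_+^s$, and we integrate.
\end{proof}

\subsection{Flatness at nondegenerate scales}
We measure flatness in the sense of Reifenberg.

\begin{definition}
An open set $\Omega$ is \emph{$\delta$-flat in $B_r(z)$}, in the direction $e\in\Sp$, if
\[
B_r(z)\cap\{(x-z)\cdot e>\delta r\}\subset\Omega\cap B_r(z)\subset\{(x-z)\cdot e\ge-\delta r\}.
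\]
It is \emph{$\delta$-flat up to scale $R$} if $0\in\partial\Omega$ and, for all $z\in\partial\Omega\cap B_R$ and $r\le R$, it is $\delta$-flat in $B_r(z)$ in some direction.
\end{definition}

For a solution $u$, with $v=u-\phi$ and $z\in\partial\Omega$, we set
\[
m(z,r)=\|\nabla v\|_{L^\infty(B_r(z))}>0,\qquad q(z,r)=\fint_{B_r(z)}\nabla v,\qquad
\nu(z,r)=\frac{q(z,r)}{|q(z,r)|},
\]
the last one when $q(z,r)\ne0$. Let $c_*=\frac12\fint_{B_1}(x_n)_+^s$.

\begin{lemma}\label{lem:flat}
Let $s<\beta<\min\{1,2s\}$. For every $\delta>0$ there is $A\ge1$ with the following property. If $u$ is a normalized solution, $z\in\partial\Omega$, and
\begin{equation}\label{eq:nondeg}
\sup_{R\ge r}R^{-\beta}m(z,R)\ge A,
\end{equation}
then
\begin{equation}\label{eq:ratio}
|q(z,r)|\ge c_*m(z,r),\qquad\Big|\frac{m(z,r/2)}{m(z,r)}-2^{-s}\Big|\le\delta,
\end{equation}
and $\Omega$ is $\delta$-flat in $B_r(z)$ in the direction $\nu(z,r)$.
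\end{lemma}

\begin{proof}
Consider any sequence of operators $L_k$, normalized solutions $u_k$ with obstacles $\phi_k$, free boundary points $z_k$, and radii $r_k$, for which the suprema $\Theta_k$ in \eqref{eq:nondeg} tend to infinity. It suffices to prove the conclusion along a subsequence. Choose $R_k\ge r_k$ with $R_k^{-\beta}m_k(z_k,R_k)\ge(1-\frac1k)\Theta_k$. Since $m_k\le1$, we have $R_k\to0$. The functions
\[
v_k(x)=\frac{(u_k-\phi_k)(z_k+R_kx)}{\Theta_kR_k^{1+\beta}}
\]
satisfy
\begin{equation}\label{eq:max}
\|\nabla v_k\|_{L^\infty(B_1)}\to1,\qquad\|\nabla v_k\|_{L^\infty(B_\rho)}\le\rho^\beta\quad\text{for all }\rho\ge r_k/R_k .
\end{equation}
By Lemma \ref{lem:basic}, $D^2v_k\ge-o(1)\mathrm{Id}$, and $L_k(D_hv_k)\ge-C\Theta_k^{-1}|h|^{1+\beta-2s}$ in $\{v_k>0\}$. Along a subsequence, $L_k\to L$ and $v_k\to v_\infty$ locally uniformly. By stability and Theorem \ref{thm:class}, $v_\infty=\kappa(x\cdot e-t)_+^{1+s}$. For $\xi\in\Sp$ and $0<\eps<1$, semiconvexity gives $\partial_\xi v_k\le\eps^{-1}D_{\eps\xi}v_k+o(1)$. Since $v_\infty\in C^1$, it follows that $\nabla v_k\to\nabla v_\infty$ in $L^\infty_{\rm loc}$. In particular, $\kappa>0$.

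Let $Q\subset\{x\cdot e>0\}$ be compact, and apply Lemma \ref{lem:mono} with $B_R\supset Q$. For large $k$ and $h\in Q$, we get $v_k(-h)\le v_k(0)=0$, and also $v_k(h)\ge v_k(x)$ for all $x$ near $0$. As $0\in\partial\{v_k>0\}$, this means that
\begin{equation}\label{eq:sets}
v_k=0\ \text{ on }-Q\qquad\text{and}\qquad v_k>0\ \text{ on }Q,\qquad\text{for large }k .
\end{equation}
By stability, $L(\partial_ev_\infty)=0$ in all of $\{x\cdot e>0\}$. Since $L(x\cdot e-t)_+^s<0$ in $\{x\cdot e<t\}$, we must have $t=0$. Thus $\nabla v_k\to(x\cdot e)_+^s\,e$ in $L^\infty_{\rm loc}$.

Now \eqref{eq:max} gives $\rho^s\le\rho^\beta$ for every $\rho>\liminf r_k/R_k$. Because $\beta>s$, this forces $r_k/R_k\to1$. The convergence of the gradients then yields \eqref{eq:ratio} for large $k$, and $\nu_k(z_k,r_k)\to e$. Flatness follows from \eqref{eq:sets}.
\end{proof}

\begin{remark}\label{rem:C1}
It follows that $u\in C^1(\R^n)$. Indeed, take $\delta<1-2^{-s}$ and $z\in\partial\Omega$. Either $m(z,r)\le Ar^\beta$ for all $r$, or \eqref{eq:ratio} holds for all small $r$. In both cases $m(z,r)\to0$ as $r\to0$. Moreover, $\nabla v$ is continuous in $\Omega$ by Theorem \ref{thm:RS}(i), and vanishes a.e.\ outside $\Omega$.
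\end{remark}

\section{Regularity of the free boundary}\label{sec:reg}

We now prove a linear estimate and construct a comparison function. Theorem \ref{thm:main} will follow from these and Lemma \ref{lem:flat}.

\subsection{A linear estimate in flat domains}
In this subsection $\Omega$ is any open set, and $d=\dist(\cdot,\R^n\setminus\Omega)$. We first need a modulus of continuity at the boundary. As usual, the barrier is a small power of the distance; compare \cite[Appendix B]{FR24}.

\begin{lemma}\label{lem:modulus}
Let $b\in(0,2s)$. There are $\delta_1,\tau,C>0$ such that the following holds. If $\Omega$ is $\delta_1$-flat up to scale $1/\delta_1$, and $w\in C(\R^n)$ satisfies $|w|\le(1+|x|)^b$ in $\R^n$ and $|Lw|\le d^{-s}$ in $\Omega\cap B_2$, then
\[
|w|\le\sup_{B_2\setminus\Omega}|w|+Cd^\tau\quad\text{in }B_1 .
\]
\end{lemma}

\begin{proof}
Let $M=3/\delta_0$ and $\delta_1=1/(6M)$. Fix a smooth $\chi\ge0$ that vanishes in $B_1$ and equals $(1+|x|)^b$ outside $B_2$. Suppose that $w-\chi-C_1d^\tau$ exceeds $\sup_{B_2\setminus\Omega}|w|$ somewhere. Then it has a global maximum at a point $x\in\Omega\cap B_2$. Let $z\in\partial\Omega$ be a closest point to $x$, let $t=|x-z|<2$, and let $\varphi=|\cdot-z|^\tau$. Then $\varphi\ge d^\tau$, with equality at $x$. By Lemma \ref{lem:touch} and maximality,
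\begin{equation}\label{eq:bar}
t^{-s}\ge Lw(x)\ge L\chi(x)+C_1\Big(L\varphi(x)+\int(\varphi-d^\tau)(x+y)K(\dd y)\Big).
\end{equation}
Let $e$ be a direction of flatness in $B_{3Mt}(z)$. The points $x+r\theta$ with $Mt<r<2Mt$ and $\theta\cdot e\le-\delta_0$ lie in $B_{3Mt}(z)\setminus B_t(z)$ and satisfy $(x+r\theta-z)\cdot e<-2t$. So they are outside $\Omega$. By Lemma \ref{lem:kernel}(i), the integral in \eqref{eq:bar} is at least $c\,t^{\tau-2s}$, with $c>0$ independent of $\tau$. On the other hand, by scaling,
\[
t^{2s-\tau}L\varphi(x)\ge-C\tau-\int_{|y|>1/2}\big((1+|y|)^\tau-1\big)K(\dd y)\ge-\frac c2
\]
for a small $\tau\in(0,s)$. Thus \eqref{eq:bar} gives $\frac c2C_1t^{\tau-2s}\le C+t^{-s}$, which is false for large $C_1$. The same argument applies to $-w$.
\end{proof}

The main estimate says that the mean of a solution over a small ball controls its size at all larger scales.

\begin{proposition}\label{prop:linear}
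Let $b\in(s,2s)$. There are $\delta,C>0$ such that the following holds. Let $\Omega$ be $\delta$-flat up to scale $1$, and let $w\in C(\R^n)$ satisfy
\[
|w|\le N(1+|x|)^b\ \text{ in }\R^n,\qquad |w|\le N|x|^b\ \text{ in }\R^n\setminus\Omega,\qquad
|Lw|\le Nd^{b-2s}\ \text{ in }\Omega\cap B_1 .
\]
Then
\[
R^{-b}\|w\|_{L^\infty(B_R)}\le C\Big(N+r^{-b}\Big|\fint_{B_r}w\Big|\Big)\qquad\text{for all }0<r\le R .
\]
\end{proposition}

If the bound on $Lw$ is only known in $\Omega\cap B_\rho$, with $\rho<1$, we can apply the proposition to $w(\rho\,\cdot)$. The conclusion then holds for the same $\delta$, with $C\rho^{-b}$ in place of $C$.

\begin{proof}
We may take $N=1$. If the statement fails, there are operators $L_k$, sets $\Omega_k$ that are $\frac1k$-flat up to scale $1$, functions $w_k$ as above, and radii $r_k$ such that
\begin{equation}\label{eq:contra}
\Theta_k:=\sup_{R\ge r_k}R^{-b}\|w_k\|_{L^\infty(B_R)}>k\Big(1+r_k^{-b}\Big|\fint_{B_{r_k}}w_k\Big|\Big).
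\end{equation}
By the growth of $w_k$, the supremum is attained at some $R_k\to0$. Let $W_k(x)=w_k(R_kx)/(\Theta_kR_k^b)$, $U_k=R_k^{-1}\Omega_k$, and $d_k=\dist(\cdot,\R^n\setminus U_k)$. Then
\begin{equation}\label{eq:max2}
\|W_k\|_{L^\infty(B_1)}=1,\qquad\|W_k\|_{L^\infty(B_\rho)}\le\rho^b\quad\text{for all }\rho\ge r_k/R_k,
\end{equation}
and
\[
|W_k|\le\tfrac1k|x|^b\ \text{ in }\R^n\setminus U_k,\qquad|L_kW_k|\le\tfrac1kd_k^{b-2s}\ \text{ in }U_k\cap B_{1/R_k}.
\]
The set $U_k$ is $\frac1k$-flat in the ball of radius $\min\{\sqrt k,1/R_k\}$ around $0$. Hence, along a subsequence, $d_k\to(x\cdot e)_+$ locally uniformly for some $e\in\Sp$, and $L_k\to L$.

By Theorem \ref{thm:RS}(i), the $W_k$ are equicontinuous on compact subsets of $\{x\cdot e>0\}$. By Lemma \ref{lem:modulus}, rescaled, $|W_k|\le o(1)+C_\rho d_k^\tau$ in each ball $B_\rho$. So a subsequence converges locally uniformly in $\R^n$ to a continuous function $W$ of growth $b$, which vanishes in $\{x\cdot e\le0\}$ and solves $LW=0$ in $\{x\cdot e>0\}$. By Theorem \ref{thm:RS}(iii) and \eqref{eq:max2}, $W=\pm(x\cdot e)_+^s$.

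As before, \eqref{eq:max2} gives $\rho^s\le\rho^b$ for $\rho>\liminf r_k/R_k$, so $r_k/R_k\to1$. But then \eqref{eq:contra} implies $\fint_{B_1}W=0$, a contradiction.
\end{proof}

\subsection{A regularized distance}
The next lemma uses Lieberman's regularized distance \cite{Lie85}. We compare it with its linearization, as in \cite[Section 2]{RS17}, and use \eqref{eq:sigma} in place of a pointwise bound on the kernel. We write $x=(x',x_n)$.

\begin{lemma}\label{lem:dist}
Assume \eqref{eq:sigma}. Let $g:\R^{n-1}\to\R$ satisfy $g(0)=0$, $\nabla g(0)=0$, $|\nabla g|\le\frac12$ and $[\nabla g]_{C^\gamma}\le N$. Then there is $\psi\in C(\R^n)$ such that
\[
\tfrac23\big(x_n-g(x')\big)_+\le\psi_+(x)\le2\big(x_n-g(x')\big)_+,\qquad|\psi(x)-x_n|\le C|x|^{1+\gamma}\qquad\text{in }\R^n,
\]
and $|L(\psi_+^s)|\le C\psi^{\alpha-s}$ in $\{\psi>0\}\cap B_1$. Here $C$ also depends on $N$.
\end{lemma}

\begin{proof}
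Let $\omega$ be a mollifier supported in the unit ball of $\R^{n-1}$, and set
\[
F(x',t)=t+\int g(x'+t\xi)\,\omega(\xi)\,\dd\xi .
\]
Then $F(x',0)=g(x')$, $\frac12\le\partial_tF\le\frac32$, $|\nabla_{x'}F|\le\frac12$, $[\nabla F]_{C^\gamma}\le C$, and $|D^2F|\le C|t|^{\gamma-1}$ for $t\ne0$. Define $\psi$ by $F(x',\psi(x))=x_n$. Implicit differentiation gives
\[
\tfrac23\le|\nabla\psi|\le3,\qquad[\nabla\psi]_{C^\gamma(\R^n)}\le C,\qquad|D^2\psi|\le C\psi^{\gamma-1}\ \text{ in }\{\psi>0\}.
\]
Since $\psi(0)=0$ and $\nabla\psi(0)=e_n$, the first two claims follow.

Fix $x\in B_1$ with $t=\psi(x)\in(0,3)$, and let $\ell(y)=t+\nabla\psi(x)\cdot y$. By Theorem \ref{thm:RS}(iii), $L(\ell_+^s)(0)=0$. Therefore
\[
|L(\psi_+^s)(x)|\le\int G(y)K(\dd y),\qquad G(y)=\big|\psi_+^s(x+y)-\ell_+^s(y)\big| .
\]
For $|y|\le t/6$, both $\psi(x+y)$ and $\ell(y)$ are at least $t/2$, so $G(y)\le Ct^{s+\gamma-2}|y|^2$. This region contributes at most $Ct^{\gamma-s}\le Ct^{\alpha-s}$.

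For the other $y$ we use the inequality $|a_+^s-b_+^s|\le C|a-b|^{s+\sigma}|b|^{-\sigma}$. It holds because $s+\sigma\le1$: consider separately the cases $|a-b|\ge|b|/2$ and $|a-b|<|b|/2$. Since $|\psi(x+y)-\ell(y)|\le C|y|^{1+\gamma}$ and $\gamma(s+\sigma)=\alpha$, we get
\[
G(y)\le C|y|^{s+\sigma+\alpha}|\ell(y)|^{-\sigma}.
\]
Moreover, $\int_R^{2R}|\ell(r\theta)|^{-\sigma}\dd r\le CR^{1-\sigma}|\nabla\psi(x)\cdot\theta|^{-\sigma}$. By \eqref{eq:sigma}, the annulus $B_{2R}\setminus B_R$ thus contributes at most $CR^{\alpha-s}$. Summing over $R=2^jt/6$, $j\ge0$, completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}
Let $u$ be normalized; it is $C^1$ by Remark \ref{rem:C1}. We first prove (ii) and (iii), with $x_0=0$. Let $\beta=s+\alpha$, let $\gamma$ be as in \eqref{eq:sigma}, and fix $\eta\in(0,\alpha)$ such that
\[
b:=s+\gamma+\eta<\min\{1,2s\}.
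\]
Fix $\delta\le\frac1{100}$ so small that $2^{-s}-\delta\ge2^{-s-\eta}$ and Proposition \ref{prop:linear} holds for both exponents $\beta$ and $b$. Let $A$ be given by Lemma \ref{lem:flat}. A radius is called dyadic if it is an integer power of $2$.

\textbf{Step 1:} \emph{Dichotomy.}
If $m(0,r)<4Ar^\beta$ for all dyadic $r$, then $0\le v\le8A|x|^{1+\beta}$. In this case (ii) holds with $c_{x_0}=0$, and (iii) is void.

Otherwise, let $r_0$ be the largest dyadic radius with $m(0,r_0)\ge4Ar_0^\beta$. Since $m\le1$, we have $r_0<1$. Until the end of Step 4, we replace $u$ and $\phi$ by $r_0^{-1-\beta}u(r_0\,\cdot)$ and $r_0^{-1-\beta}\phi(r_0\,\cdot)$, keeping the notation. The hypothesis \eqref{eq:nondeg} and the conclusions of Lemma \ref{lem:flat} are invariant under this rescaling. We now have
\begin{equation}\label{eq:resc}
m(0,1)\ge4A,\qquad|\nabla v|\le8A(1+|x|)^\beta,\qquad[\nabla\phi]_{C^\beta(\R^n)}\le1,\qquad[\nabla\phi]_{C^b(\R^n)}\le1 .
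\end{equation}
For $z\in\partial\Omega\cap B_2$ we have $m(z,4)\ge4^\beta A$, so \eqref{eq:nondeg} holds for all $r\le4$. Hence $\Omega$ is $\delta$-flat in $B_r(z)$ in the direction $\nu(z,r)$. Iterating \eqref{eq:ratio}, we also find
\begin{equation}\label{eq:lower}
|q(z,r)|\ge c_*m(z,r)\ge c\,r^{s+\eta}\qquad\text{for dyadic }r\le4 .
\end{equation}

\textbf{Step 2:} \emph{The normal is H\"older continuous.}
Let $z\in\partial\Omega\cap B_1$, let $r\le1$ be dyadic, and let $\bar z\in\partial\Omega$ with $|\bar z-z|\le r$. Write $\nu=\nu(z,r)$ and $\bar\nu=\nu(\bar z,2r)$. For a unit vector $\xi\perp\nu$, consider
\[
w(x)=\partial_\xi u(z+x)-\partial_\xi\phi(z).
\]
It solves $Lw=0$ in $\Omega-z$, and it differs from $\partial_\xi v(z+x)$ by at most $|x|^b$. The latter function vanishes outside $\Omega-z$ and has mean zero on $B_r$. So Proposition \ref{prop:linear} gives $|\partial_\xi v|\le Cr^b$ in $B_{3r}(z)$. Averaging over $B_{2r}(\bar z)$ and using \eqref{eq:lower}, we get $|\xi\cdot\bar\nu|\le Cr^\gamma$.

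Next, $z\notin\Omega$ and $z+\frac r2\nu\in\Omega$, so flatness in $B_{2r}(\bar z)$ implies $\nu\cdot\bar\nu\ge-8\delta$. These two facts give
\[
|\nu(z,r)-\nu(\bar z,2r)|\le Cr^\gamma .
\]
Summing over dyadic radii, we see that $\nu(z,r)$ has a limit $\nu(z)$ along them, and that
\begin{equation}\label{eq:normal}
|\nu(z,r)-\nu(z)|\le Cr^\gamma,\qquad|\nu(z)-\nu(\bar z)|\le C|z-\bar z|^\gamma\qquad\text{for }z,\bar z\in\partial\Omega\cap B_1 .
\end{equation}

\textbf{Step 3:} \emph{Proof of} (iii).
Rotate so that $\nu(0)=e_n$. By \eqref{eq:normal}, there is a small constant $\rho>0$ such that $|\nu(z,r)-e_n|\le\delta$ for $z\in\partial\Omega\cap B_{4\rho}$ and dyadic $r\le16\rho$. For such $z$ and for $x\in B_{4\rho}$, we use flatness at the dyadic radius with $r/2\le|x-z|<r$ and obtain
\[
x\in\Omega\ \text{ if }\ x_n-z_n>3\delta|x-z|,\qquad x\notin\Omega\ \text{ if }\ x_n-z_n<-3\delta|x-z| .
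\]
Thus, in the cylinder $\{|x'|<2\rho,\ |x_n|<2\rho\}$, we have $\Omega=\{x_n>g(x')\}$ for a function $g$ with $g(0)=0$ and Lipschitz constant at most $4\delta$.

Since $\eta<\alpha$, \eqref{eq:lower} shows that $r^{-\beta}m(z,r)\to\infty$ as $r\to0$. So Lemma \ref{lem:flat} applies with any flatness parameter once $r$ is small. It follows that the graph of $g$ has a tangent plane at each of its points $z$, with normal $\nu(z)$. By \eqref{eq:normal}, $[\nabla g]_{C^\gamma}\le C$, and $\nabla g(0)=0$.

\textbf{Step 4:} \emph{Proof of} (ii).
Multiply $g$ by a cutoff that equals $1$ for $|x'|\le\rho$, is supported in $\{|x'|<2\rho\}$, and has gradient at most $2/\rho$. The product has gradient at most $20\delta$, so Lemma \ref{lem:dist} applies to it. Let $\Phi=\psi_+^s$. Then $\Phi\le C|x|^s$, $\Phi=0$ in $B_\rho\setminus\Omega$, and $|L\Phi|\le Cd^{\beta-2s}$ in $\Omega\cap B_\rho$, because $d\le x_n-g(x')$ there.

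Let $w=\partial_nu-\partial_n\phi(0)$, and choose $a_r\in\R$ such that $w-a_r\Phi$ has mean zero on $B_r$. By \eqref{eq:resc} and Proposition \ref{prop:linear}, now with exponent $\beta$,
\[
\|w-a_r\Phi\|_{L^\infty(B_R)}\le C(1+|a_r|)R^\beta\qquad\text{for all }R\ge r .
\]
Since $\Phi(Re_n)\ge(2R/3)^s$ and $\beta>s$, one small fixed value of $R$ shows that $|a_r|\le C$ for all small $r$. Let $a$ be a limit point of $a_r$ as $r\to0$. Using \eqref{eq:resc} again, we get
\[
|\partial_nv-a\Phi|\le C|x|^\beta\quad\text{in }\R^n,\qquad|a|\le C .
\]
For $x\in B_\rho$, we integrate this along the vertical segment from $(x',-|x|)$, where $v$ vanishes, to $x$. By Lemma \ref{lem:dist}, the integral of $\Phi$ lies between the two numbers $\frac1{1+s}(x_n\pm C|x|^{1+\gamma})_+^{1+s}$. As $\gamma>\alpha$,
\[
\Big|v(x)-\frac a{1+s}(x_n)_+^{1+s}\Big|\le C|x|^{1+\beta}.
\]
Since $v\ge0$, we have $a\ge0$. By \eqref{eq:resc}, the inequality also holds for $|x|\ge\rho$. Undoing the rescaling, we obtain (ii) with the same constant $C$ and $c_{x_0}=ar_0^\alpha/(1+s)$.

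\textbf{Step 5:} \emph{Proof of} (i).
We return to the normalized solution and use (ii) in case (b), with $\alpha=\frac s2\min\{s,1-s\}$. All constants now depend only on $n,s,\lambda,\Lambda$. Let $\bar d=\min\{1,\dist(\cdot,\R^n\setminus\Omega)\}$. Since $v\le1$, (ii) gives $c_{x_0}\le C$, and hence $v\le C\bar d^{\,1+s}$. By semiconvexity, for every $\xi\in\Sp$,
\[
\bar d(x)\,\partial_\xi v(x)\le v\big(x+\bar d(x)\xi\big)+\tfrac12\bar d(x)^2\le C\bar d(x)^{1+s}.
\]
Thus $|\nabla v|\le C\bar d^{\,s}$ in $\Omega$, while $\nabla v=0$ outside $\Omega$. Fix $x\in\R^n$, and set $r=\bar d(x)$ and $w=\nabla u-\nabla\phi(x)$. Then
\[
|w(y)|\le C(r+|x-y|)^s\qquad\text{for all }y\in\R^n .
\]
If $|x-y|\ge r/2$, this already gives $|\nabla u(x)-\nabla u(y)|\le C|x-y|^s$. If $|x-y|<r/2$, the same bound follows from Theorem \ref{thm:RS}(i), applied to $r^{-s}w(x+r\,\cdot)$, because $Lw=0$ in $B_r(x)$. Together with Lemma \ref{lem:basic}, this proves (i).
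\end{proof}

\end{document}
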